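\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Lie}{\mathbf{Lie}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{Flat families and moduli of nilpotent Lie algebras}
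\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the variety of $n$-dimensional Lie algebras near its nilpotent points using two kinds of explicit flat families, analogous to the polygon and bounding cochain deformations that Lekili attaches to immersed curves. Over an algebraically closed field of characteristic zero, we prove Vergne's conjecture: no nilpotent Lie algebra of dimension at least $2$ is rigid. We also disprove the stronger conjecture of Grunewald and O'Halloran that every such algebra is a degeneration of a non-isomorphic Lie algebra. In fact, for $n=26$ and for every $n\geq 50$, the variety has an irreducible component all of whose points are nilpotent.
\end{abstract}

Can a nilpotent Lie algebra be generic among {\it all} Lie algebras of its dimension?

Fix an algebraically closed field $k$ of characteristic zero and an integer $n\geq 2$, and let $\Lie_n$ be the variety of Lie brackets on $k^n$. Two old conjectures predict a negative answer. The first goes back to Vergne \cite{Vergne} and says that no nilpotent Lie algebra is {\it rigid}, that is, has an open orbit in $\Lie_n$. The second, stronger one is due to Grunewald and O'Halloran \cite{GO}. It says that every nilpotent Lie algebra lies in the orbit closure of a non-isomorphic Lie algebra. We prove the first and disprove the second.

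Our approach has a parallel in Lekili's work on associative algebras \cite{Lekili}. He explores their moduli through explicit flat families over affine spaces, which he obtains from an immersed curve by turning on two kinds of parameters. Weights $s$ on polygons create new products, and a bounding cochain $\fb$ creates idempotents. Flatness couples the two, so that one kind of parameter can obstruct the other, and some of the resulting families sweep out entire irreducible components. For a Lie algebra $\fg$, the corresponding operations are:

(i) Adding to the bracket a 2-cocycle $s$ with values in the center,

(ii) Writing $\fg=\fh\oplus kx$ for an ideal $\fh$, and adding a derivation $\fb$ of $\fh$ to the action of $x$.

Operation (i) preserves nilpotency, whereas (ii) may destroy it. We show that (ii) always produces a non-trivial deformation of a nilpotent Lie algebra. We then show that a suitable central term can obstruct everything except (i). The proofs are algebraic and do not require Floer theory.

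\begin{thm}\label{vergne}
Let $\fg$ be a nilpotent Lie algebra of dimension $n\geq 2$. There is a line of type {\rm (ii)} through $\fg$ in $\Lie_n$ on which only finitely many points are isomorphic to $\fg$. In particular, $\fg$ is not rigid.
\end{thm}

\begin{thm}\label{component}
Let $n=26$ or $n\geq 50$. Then $\Lie_n$ has a generically smooth irreducible component consisting entirely of nilpotent Lie algebras of class at most $3$. A general member of this component is not a degeneration of any non-isomorphic Lie algebra.
\end{thm}

The class in Theorem \ref{component} cannot be lowered to $2$ (see Example \ref{graded}). Both conjectures were known for algebras with a non-zero semisimple derivation and in low dimensions, as we review in Section 1. The new step in Theorem \ref{vergne} is to treat all ideals $\fh$ of codimension one at once. They form a projective space, and the tautological bundle has negative degree on every curve in it. This rules out curves of isomorphic ideals when their derivations are nilpotent.

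Our smallest example for Theorem \ref{component} is easy to display. It is spanned by an 8-dimensional center $\fz$ and by vectors $x_i,y_i,w_i,x_i',y_i',w_i'$ for $i=1,2,3$, with $[x_i,y_i]=w_i$ and $[x_i',y_i']=w_i'$. For each $i$, the eight brackets
\[
[x_i,w_i],\ [y_i,w_i],\ [x_i',w_i'],\ [y_i',w_i'],\ [x_i,x_i'],\ [x_i,y_i'],\ [y_i,x_i'],\ [y_i,y_i']
\]
form a basis of $\fz$, and the remaining brackets vanish. If the three bases are in general position, then every deformation of this algebra is nilpotent.

\section{Moduli of Lie algebras}

The Jacobi identity defines $\Lie_n$ as a closed subscheme of $\Hom(\Lambda^2k^n,k^n)$. The group $GL_n$ acts by $(g\cdot\mu)(a,b)=g\mu(g^{-1}a,g^{-1}b)$, and its orbits are the isomorphism classes. The orbit of $\fg$ is isomorphic to $GL_n/\Aut(\fg)$, and the Lie algebra of $\Aut(\fg)$ is $\Der(\fg)$. The boundary of an orbit is a union of orbits of smaller dimension. Points of the closure of the orbit of $\fg$ are called {\it degenerations} of $\fg$, and points of its boundary are {\it proper} degenerations. A rigid algebra is never a proper degeneration.

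The Zariski tangent space to $\Lie_n$ at $\fg$ is the space $Z^2(\fg,\fg)$ of Chevalley--Eilenberg cocycles, and the tangent space to the orbit is the space $B^2(\fg,\fg)$ of coboundaries \cite{NR}. We omit the coefficients from the notation when they are the trivial module $k$.

For $D\in\Der(\fh)$, we write $\fh\rtimes_Dk$ for the Lie algebra $\fh\oplus kx$ in which $\fh$ is an ideal and $[x,a]=Da$ for $a\in\fh$. If it is nilpotent, then so is $D$.

\begin{example}\label{graded}
Suppose that $\fg=\bigoplus_{i>0}\fg_i$ is graded and $n\geq2$. Take a non-zero homogeneous element $x$ of lowest degree $p$ and a graded complement $\fh$, which is an ideal. Let $E$ be the derivation of $\fh$ that acts by $i$ in degree $i$. For $t\neq0$, the algebra $\fh\rtimes_{\ad x+tE}k$ is not nilpotent. The automorphism of $\fh$ acting by $c^i$ in degree $i$ conjugates $\ad x+tE$ to $c^p(\ad x+c^{-p}tE)$, so these algebras are all isomorphic. Hence $\fg$ is a proper degeneration. This applies to every nilpotent Lie algebra of class at most $2$.
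\end{example}

\subsection{Known cases}

A Lie algebra is {\it characteristically nilpotent} if all of its derivations are nilpotent. The first example was found by Dixmier and Lister \cite{DL}. Carles \cite{Carles} showed that a rigid nilpotent Lie algebra would have to be characteristically nilpotent. Deformations of type (ii) were used by Grunewald and O'Halloran \cite{GO} to prove non-rigidity in further cases. Building on them, Herrera-Granada and Tirao \cite{HT} proved that every nilpotent Lie algebra with a non-zero semisimple derivation is a proper degeneration, which generalizes Example \ref{graded}. They also settled dimension $7$, where characteristically nilpotent algebras first appear.

Beyond this, the results we know of concern special classes. Filiform algebras of dimension $8$ are proper degenerations \cite{HT2}, and those of dimensions $9$, $10$ and $11$ are not rigid \cite{TV}. Further constructions of non-trivial deformations appear in \cite{BTS}.

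To prove Theorem \ref{component}, we recognize a component by checking that an explicit family fills the tangent space. For commutative algebras, this method goes back to Iarrobino and Emsalem \cite{IE} and Shafarevich \cite{Shaf}. Their examples are graded. By Example \ref{graded}, ours cannot be.

\section{Flat families}

\begin{definition}\label{families}
Let $\fg$ be a Lie algebra.
\begin{enumerate}[(i)]
\item Let $\fz\subset\fg$ be a central subspace and let $\fq=\fg/\fz$. For a cocycle $s\in Z^2(\fq,\fz)$, let $\fg^s$ be the space $\fg$ with the bracket $[a,b]+s(\bar a,\bar b)$.
\item Let $\fh\subset\fg$ be an ideal of codimension one and let $x\notin\fh$. For $\fb\in\Der(\fh)$, let $\fg^{\fb}=\fh\rtimes_{\ad x+\fb}k$.
\end{enumerate}
\end{definition}

In each case the Jacobi identity holds for all values of the parameter, so we obtain an affine subspace of $\Lie_n$ through $\fg$.

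\begin{rmk}
The family (ii) is a bounding cochain deformation over a circle. Let $\bar e$ be the generator of $H^1(S^1)$. The cochain complex of $\fg^{\fb}$ is $H^*(S^1)\otimes\Lambda\fh^*$, with the differential of $\fg$ twisted by $\bar e\otimes\fb$. The Maurer--Cartan equation holds because $\bar e^2=0$.
\end{rmk}

\begin{example}
The curve with Gauss word $1^+2^+3^-1^-3^+2^-$ gives in \cite{Lekili} a flat family of 4-dimensional associative algebras over $k[t_1,t_2,t_3,s]/(t_1t_2,t_1t_3,t_1s)$. Here $s$ is the weight of a triangle, and the $t_i$ are the coefficients of the bounding cochain. The commutators are
\[
[x_2,x_3]=sx_1,\qquad [x_1,x_2]=-t_2x_1-t_1x_2,\qquad [x_1,x_3]=t_3x_1+t_1x_3.
\]
Turning on $s$ alone is a deformation of type (i), from the abelian Lie algebra to the Heisenberg algebra. Turning on $t_1$ alone is a non-nilpotent deformation of type (ii). The equation $t_1s=0$ says that, in the associative family, the first obstructs the second. Similar behaviour appears in the proof of Theorem \ref{component}.
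\end{example}

\subsection*{Type (ii): non-rigidity}

We need a special case of a theorem of Dixmier \cite{Dixmier}, whose proof we recall.

\begin{prop}\label{dixmier}
A nilpotent Lie algebra $\fh$ of dimension at least $2$ satisfies $\dim H^1(\fh,\fh)\geq2$.
\end{prop}

\begin{proof}
Let $\fa\neq0$ be a nilpotent Lie algebra acting by nilpotent operators on a finite-dimensional space $M\neq0$. Write $\fa=\fa'\oplus kx$ with $\fa'$ an ideal. There is an exact sequence
\[
0\to M^{\fa'}/xM^{\fa'}\to H^1(\fa,M)\to H^1(\fa',M)^x\to0,
\]
and $x$ acts nilpotently on $M^{\fa'}$ and $H^1(\fa',M)$. The first term is non-zero by Engel's theorem, so $H^1(\fa,M)\neq0$. If $\dim\fa\geq2$, the same conclusion holds for $\fa'$, and so the last term is non-zero as well. Now take $\fa=M=\fh$.
\end{proof}

The next statement contains the global part of the argument.

\begin{prop}\label{finite}
Let $\fg$ be a Lie algebra of dimension $n\geq2$ with $\fg\neq[\fg,\fg]$. Suppose that every derivation of every ideal of codimension one has trace zero. Then some ideal of codimension one is isomorphic, as a Lie algebra, to only finitely many ideals of $\fg$.
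\end{prop}

\begin{proof}
The ideals of codimension one are the hyperplanes containing $[\fg,\fg]$, so they form a projective space $\mathbb P$. They are the fibers of the bundle
\[
\mathcal H=\ker\big(\fg\otimes\mathcal O_{\mathbb P}\to\mathcal O_{\mathbb P}(1)\big),\qquad \det\mathcal H\cong\mathcal O_{\mathbb P}(-1).
\]
Let $\pi:\mathrm{Fr}\to\mathbb P$ be the frame bundle of $\mathcal H$. A frame $f$ is a linear isomorphism from $k^{n-1}$ to an ideal. Pulling back the bracket along $f$ defines a morphism
\[
c:\mathrm{Fr}\to\Lie_{n-1},\qquad c(fg)=g^{-1}\cdot c(f)\quad\text{for }g\in GL_{n-1}.
\]

Among the orbits that meet the image of $c$, choose an orbit $O$ of smallest dimension. Let $\fh$ be an ideal in this isomorphism class. The image of $c$ misses the boundary of $O$, so $c^{-1}(O)$ is closed. Hence the set $F\subset\mathbb P$ of ideals isomorphic to $\fh$ is closed. We give it the reduced structure.

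Since $\Der(\fh)$ consists of traceless operators, the determinant is trivial on the identity component of $\Aut(\fh)$. Thus $\det^N$ is trivial on $\Aut(\fh)$ for some $N\geq1$. It descends to an invertible regular function $\chi$ on $O\cong GL_{n-1}/\Aut(\fh)$ with $\chi(g\cdot\mu)=\det(g)^N\chi(\mu)$. For a frame $f=(f_1,\ldots,f_{n-1})\in\pi^{-1}(F)$, the element
\[
\chi(c(f))\,(f_1\wedge\cdots\wedge f_{n-1})^{\otimes N}
\]
is unchanged when $f$ is replaced by $fg$. It therefore defines a nowhere vanishing section of $\mathcal O_{\mathbb P}(-N)|_F$. An ample line bundle on a projective variety can be trivial only in dimension zero. Hence $F$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vergne}]
For each ideal $\fh$ of codimension one, let
\[
U_{\fh}=\{D\in\Der(\fh):\fh\rtimes_Dk\cong\fg\}.
\]
If some $U_{\fh}$ is not Zariski dense in $\Der(\fh)$, then a line through $\ad x$ that is not contained in the closure of $U_{\fh}$ has the required property. So we assume that every $U_{\fh}$ is dense, and derive a contradiction.

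The elements of $U_{\fh}$ are nilpotent. By density, every derivation of every $\fh$ is nilpotent. In particular $\dim\fh\geq2$, and Proposition \ref{finite} applies. Fix an ideal $\fh$ such that the set $F$ of ideals of $\fg$ isomorphic to $\fh$ is finite.

For each $D\in U_{\fh}$, choose an isomorphism $\fh\rtimes_Dk\to\fg$. It carries $\fh$ to a member of $F$. If $D$ and $D'$ give the same member, we get an isomorphism $\fh\rtimes_Dk\to\fh\rtimes_{D'}k$ that preserves $\fh$. This means that
\begin{equation}\label{conj}
\alpha D\alpha^{-1}=cD'+\ad y\qquad\text{for some }\alpha\in\Aut(\fh),\ c\in k^\times,\ y\in\fh.
\end{equation}
Thus $U_{\fh}$ lies in finitely many classes for the equivalence relation \eqref{conj}.

Let $\fo=\Der(\fh)/\ad\fh=H^1(\fh,\fh)$ and $\bar\fo=\fo/[\fo,\fo]$. The Lie algebra $\Der(\fh)$ acts trivially on $\bar\fo$, so $\Aut(\fh)$ acts on $\bar\fo$ through a finite group. Hence the image of $U_{\fh}$ in $\bar\fo$ lies in finitely many lines through the origin. This image is dense, so $\dim\bar\fo\leq1$. By Engel's theorem $\fo$ is nilpotent, so it is generated by at most one element, and $\dim\fo\leq1$. This contradicts Proposition \ref{dixmier}.

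Finally, an open orbit containing $\fg$ would meet any line through $\fg$ in a cofinite set. Hence $\fg$ is not rigid.
\end{proof}

\subsection*{Type (i): the building block}

For a Lie algebra $\fa$, we let a cochain $\omega\otimes a\in\Lambda^p\fa^*\otimes\fa$ act on $\Lambda\fa^*$ by the derivation $\omega\wedge\iota_a$. This identifies the cochain complex of $\fa$ with coefficients in $\fa$ with the derivations of $\Lambda\fa^*$. Up to sign, the differential becomes the graded commutator with $d$. Hence $H^*(\fa,\fa)$ acts on $H^*(\fa)$. For a 2-form $e$, a 1-cochain $D$ and a 2-cochain $\psi$, we have
\[
(D\cdot e)(a,b)=e(Da,b)+e(a,Db),\qquad (\psi\cdot e)(a,b,c)=\sum_{\mathrm{cyc}}e(\psi(a,b),c).
\]

Let $\fn$ be the Heisenberg algebra with basis $x,y,w$ and bracket $[x,y]=w$. Let $V=\langle x,y\rangle$, and let $\xi,\eta,\zeta$ be the dual basis. Then
\[
H^1(\fn)=\langle\xi,\eta\rangle,\qquad H^2(\fn)=\langle\xi\zeta,\eta\zeta\rangle,\qquad H^3(\fn)=\Lambda^3\fn^*.
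\]
Moreover $H^0(\fn,\fn)=kw$ and $H^1(\fn,\fn)=\mathfrak{gl}(V)$, where $A\in\mathfrak{gl}(V)$ acts on $w$ by $\tr A$.

Our building block is $\fp=\fn\oplus\fn'$, where primes denote a second copy. Let $\hat V$ and $\hat V'$ be copies of $V$ and $V'$, and put
\[
S=\hat V\oplus\hat V',\qquad K=V\otimes V',\qquad \fz_0=S\oplus K.
\]
Define a cocycle $e_0\in Z^2(\fp,\fz_0)$ by
\[
e_0(v,w)=\hat v,\qquad e_0(v',w')=\hat v',\qquad e_0(v,v')=v\otimes v'\qquad(v\in V,\ v'\in V'),
\]
with all other values on pairs of basis vectors equal to zero. By the K\"unneth formula, $e_0$ identifies the 8-dimensional space $\fz_0^*$ with $H^2(\fp)$.

Let $\fd\subset\End(\fz_0)$ be the 12-dimensional space of block matrices
\begin{equation}\label{delta}
\delta=\begin{pmatrix}A_S&N\\0&A_K\end{pmatrix},\qquad
\begin{aligned}
A_S&=(A+\tr A)\oplus(A'+\tr A'),\\
A_K&=A\otimes1+1\otimes A',\\
N(v\otimes v')&=\lambda'(v')\,\hat v+\lambda(v)\,\hat v',
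\end{aligned}
\end{equation}
where $A\in\mathfrak{gl}(V)$, $A'\in\mathfrak{gl}(V')$, $\lambda\in V^*$ and $\lambda'\in V'^*$. The map $A\mapsto A+\tr A$ is injective, so $A_S$ determines $A$ and $A'$.

\begin{prop}\label{block}
\begin{enumerate}[\rm(a)]
\item The equation $D\cdot e_0=\delta\circ e_0$ defines an isomorphism $D\mapsto\delta$ from $H^1(\fp,\fp)$ to $\fd$.
\item If $\psi\in H^2(\fp,\fp)$ and $\psi\cdot e_0=0$ in cohomology, then $\psi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By the K\"unneth formula, each class in $H^1(\fp,\fp)$ has a unique representative of the form
\[
Dv=Av-\lambda(v)w',\quad Dv'=A'v'+\lambda'(v')w,\quad Dw=(\tr A)w,\quad Dw'=(\tr A')w'.
\]
Substituting in $D\cdot e_0$ gives \eqref{delta}.

(b) We first show that $H^2(\fn,\fn)$ acts faithfully on $H^1(\fn)\oplus H^2(\fn)$. Let $\theta$ be a cocycle that acts by zero. Then $\theta\xi=a\,d\zeta$ and $\theta\eta=b\,d\zeta$ for scalars $a,b$. Subtracting $[d,f]$, where $f\xi=a\zeta$, $f\eta=b\zeta$ and $f\zeta=0$, we may assume that $\theta\xi=\theta\eta=0$. The action on $H^2(\fn)$ now gives $\xi\wedge\theta\zeta=\eta\wedge\theta\zeta=0$, so $\theta\zeta=c\,d\zeta$ for a scalar $c$. Thus $\theta=[d,f']$, where $f'\xi=f'\eta=0$ and $f'\zeta=c\zeta$.

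Now let $\psi$ be as in the statement, so that it kills $H^2(\fp)$. Its component with values in $\fn$ lies in
\[
H^2(\fn,\fn)\ \oplus\ \big(H^1(\fn')\otimes\mathfrak{gl}(V)\big)\ \oplus\ \big(H^2(\fn')\otimes w\big).
\]
Only this component acts on $H^2(\fn)$, and the three summands send $H^2(\fn)$ to distinct K\"unneth summands of $H^3(\fp)$. Both $\mathfrak{gl}(V)$ and $kw$ act faithfully on $H^2(\fn)$. So the component is a class $\theta\in H^2(\fn,\fn)$ that kills $H^2(\fn)$. Likewise, the component with values in $\fn'$ is a class $\theta'\in H^2(\fn',\fn')$ that kills $H^2(\fn')$. For $\nu\in H^1(\fn)$ and $\nu'\in H^1(\fn')$, we get
\[
0=\psi\cdot(\nu\nu')=(\theta\nu)\nu'-\nu(\theta'\nu').
\]
The two terms lie in distinct K\"unneth summands. So $\theta$ and $\theta'$ also kill $H^1$, and hence vanish.
\end{proof}

The grading of $\fp$ acts with weight $3$ on $S$ and weight $2$ on $K$. We will glue copies of $\fp$ along a common center so that these gradings, and all other elements of $\fd$, become incompatible. Fix integers $m$ and $r$ with
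\begin{equation}\label{range}
m\geq3,\qquad 8\leq r\leq4\left\lfloor\frac{m+1}{2}\right\rfloor,
\end{equation}
and a vector space $\fz$ of dimension $r$.

\begin{prop}\label{general}
A general $m$-tuple of injective linear maps $g_i:\fz_0\to\fz$ has the following properties, where $S_i=g_i(S)$.
\begin{enumerate}[\rm(G1)]
\item For distinct $i,j,l$ and any $P,Q,R\in\{\hat V,\hat V'\}$, the sum $g_iP+g_jQ+g_lR$ is direct.
\item Any $m-2$ of the subspaces $g_i\fz_0$ span $\fz$.
\item Fix $j$. Suppose that $\gamma\in\Hom(\fz,\fz/S_j)$ and $\delta_i\in\fd$ satisfy $\gamma g_i=g_i\delta_i$ modulo $S_j$ for all $i\neq j$. Then $\gamma=0$ and $\delta_i=0$ for all $i\neq j$.
\end{enumerate}
\end{prop}

\begin{proof}
These are finitely many maximal rank conditions on an irreducible variety, so it suffices to satisfy each one separately. This is clear for (G1) and (G2), as $6\leq r\leq8(m-2)$.

For (G3), we first work inside $\fz_0$. Define $\phi:K\to S$ by
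\[
\phi(x\otimes x')=\phi(y\otimes y')=0,\qquad \phi(x\otimes y')=\hat y+\hat x',\qquad \phi(y\otimes x')=\hat x+\hat y'.
\]
Let $\sigma$ be the involution of $K$ that fixes $x\otimes x'$ and $y\otimes y'$ and negates $x\otimes y'$ and $y\otimes x'$. Put
\[
g^+=\begin{pmatrix}1&\phi\\0&1\end{pmatrix},\qquad g^-=\begin{pmatrix}1&0\\0&\sigma\end{pmatrix}.
\]
We claim that if $\delta^\pm\in\fd$ and the two maps $g^\pm\delta^\pm(g^\pm)^{-1}$ agree modulo $K$, then $\delta^\pm=0$. Comparing the top rows, we see that $\delta^+$ and $\delta^-$ have the same $A$ and $A'$, and that
\[
F:=A_S\phi-\phi A_K=N^+-N^-\sigma.
\]
In particular, $F(v\otimes v')\in\langle\hat v,\hat v'\rangle$ for $v\in\{x,y\}$ and $v'\in\{x',y'\}$. Write $Ax=ax+cy$ and $Ay=fx+by$, and similarly for $A'$. Then
\begin{align*}
F(x\otimes x')&=-c(\hat x+\hat y')-c'(\hat y+\hat x'),\\
F(y\otimes y')&=-f(\hat y+\hat x')-f'(\hat x+\hat y'),
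\end{align*}
so $c=c'=f=f'=0$. Given this,
\begin{align*}
F(x\otimes y')&=(2b-b')\hat y+(2a'-a)\hat x',\\
F(y\otimes x')&=(2a-a')\hat x+(2b'-b)\hat y',
\end{align*}
so $a=a'=b=b'=0$. It remains to solve $N^+=N^-\sigma$. Each of $x,y,x',y'$ occurs in one basis vector fixed by $\sigma$ and one negated by $\sigma$. Hence $\lambda^+=\lambda^-=-\lambda^+$, and likewise for $\lambda'$. This proves the claim.

Now fix $g_j$. By \eqref{range}, we can choose $\lfloor(m-1)/2\rfloor$ injections $h:\fz_0\to\fz$ with $h(K)=S_j$ whose images together span $\fz$. Let the $g_i$ with $i\neq j$ run through the maps $hg^\pm$, using each at least once. If $g_i=hg^+$ and $g_l=hg^-$, the equations in (G3) give
\[
hg^+\delta_i(g^+)^{-1}=\gamma h=hg^-\delta_l(g^-)^{-1}\quad\text{modulo }h(K).
\]
By the claim, $\delta_i=\delta_l=0$ and $\gamma h=0$. So all the $\delta_i$ vanish, and $\gamma=0$.
\end{proof}

\subsection*{Type (i): a nilpotent component}

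Fix maps $g_i$ as in Proposition \ref{general}. Let $\fq=\fp_1\oplus\cdots\oplus\fp_m$ be a sum of copies of $\fp$, and let $W_i$ be the center of $\fp_i$. Let $e_i$ be the cocycle $g_i\circ e_0$ on the $i$-th summand. We define $\fg$ to be the central extension
\[
0\to\fz\to\fg\to\fq\to0\qquad\text{with cocycle }e=e_1+\cdots+e_m.
\]
It has dimension $6m+r$ and class $3$.

The K\"unneth formula grades the cohomology of $\fq$ with coefficients in $k$ or $\fp_i$ by multidegrees in $\mathbb N^m$. We write $\epsilon_1,\ldots,\epsilon_m$ for the unit vectors, so that $e_i$ has multidegree $2\epsilon_i$.

\begin{prop}\label{inflation}
The inflation maps $H^2(\fq)\to H^2(\fg)$ and $H^2(\fq,\fq)\to H^2(\fg,\fq)$ are surjective. The kernel of the inflation map $H^3(\fq,\fz)\to H^3(\fg,\fz)$ consists of the classes $\beta\cup e$ with $\beta\in H^1(\fq)\otimes\End(\fz)$.
\end{prop}

\begin{proof}
Let $M$ be $k$ or one of the $\fp_i$. The Hochschild--Serre spectral sequence \cite{HS} converging to $H^*(\fg,M)$ has $E_2^{a,b}=H^a(\fq,M)\otimes\Lambda^b\fz^*$. Its differential $d_2$ is, up to sign, cup product with $e$ followed by contraction.

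We claim that $d_2:E_2^{a,1}\to E_2^{a+2,0}$ is injective for $a=0,1$. Let $y\in H^a(\fq,M)\otimes\fz^*$ have a non-zero component $y_{\mathbf a}$ in multidegree $\mathbf a$. At least $m-2$ indices $j$ satisfy both $a_j=0$ and $M\neq\fp_j$. By (G2), for one of them the image of $y_{\mathbf a}$ under $g_j^*:\fz^*\to\fz_0^*=H^2(\fp_j)$ is non-zero. This image is the component of $\pm d_2y$ in multidegree $\mathbf a+2\epsilon_j$. Indeed, no $e_l$ with $l\neq j$ can contribute there, as $a_l\leq1$. The claim follows.

The differential on $E_2^{0,2}$ is the inclusion $E_2^{0,2}\subset E_2^{0,1}\otimes\fz^*$ followed by $d_2\otimes1$, so it is injective too. Hence $E_3^{1,1}=E_3^{0,2}=0$. This gives the surjectivity of inflation in degree $2$. It also shows that its kernel in degree $3$ is $d_2(E_2^{1,1})$. Taking $M=k$ and tensoring with $\fz$ gives the last statement.
\end{proof}

\begin{prop}\label{tangent}
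Every class in $H^2(\fg,\fg)$ is represented by a cocycle $s\in Z^2(\fq,\fz)$.
\end{prop}

\begin{proof}
We use the exact sequence
\[
H^2(\fg,\fz)\to H^2(\fg,\fg)\to H^2(\fg,\fq)\to H^3(\fg,\fz).
\]
By Proposition \ref{inflation}, every class in $H^2(\fg,\fz)$ comes from $Z^2(\fq,\fz)$. So it suffices to show that the last map is injective.

A class in its kernel is the inflation of some $\psi\in H^2(\fq,\fq)$. The connecting map sends it to the inflation of $\pm\psi\cdot e$. By Proposition \ref{inflation} again, we obtain the flatness equation
\begin{equation}\label{flat}
\psi\cdot e=\beta\cup e\quad\text{in }H^3(\fq,\fz),\qquad\text{for some }\beta\in H^1(\fq)\otimes\End(\fz).
\end{equation}
We must show that $\psi$ inflates to zero. Since $e$ inflates to zero, we are free to change $\psi$ by $u\circ e$, for any linear map $u:\fz\to\bigoplus_jW_j$.

By the K\"unneth formula and Proposition \ref{block}(a), $\psi$ is a sum of components
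\begin{align*}
\psi_i&\in H^2(\fp_i,\fp_i),\\
D_{ji}&\in H^1(\fp_j)\otimes H^1(\fp_i,\fp_i)=H^1(\fp_j)\otimes\fd,\\
u_{ji}&\in H^2(\fp_i)\otimes W_j=\Hom(\fz_0,W_j),\\
\omega_{i,jl}&\in H^1(\fp_j)\otimes H^1(\fp_l)\otimes W_i,
\end{align*}
where $i,j,l$ are distinct and the pair $\{j,l\}$ is unordered. We examine \eqref{flat} one multidegree at a time.

\emph{Multidegree $\epsilon_i+\epsilon_j+\epsilon_l$.}

The right-hand side of \eqref{flat} has no such component. Let $a$ lie in the copy of $V$ or $V'$ in $\fp_i$, and choose $b\in\fp_j$ and $c\in\fp_l$ in the same way. Then
\[
e_i(\omega_{i,jl}(b,c),a)+e_j(\omega_{j,li}(c,a),b)+e_l(\omega_{l,ij}(a,b),c)=0.
\]
The three terms lie in three planes that are independent by (G1), so each term vanishes. The map
\[
\kappa_i:W_i\to\Hom(\fp_i,S_i),\qquad \kappa_i(\tilde w)=e_i(\tilde w,\cdot),
\]
is injective. Letting $a$, $b$ and $c$ vary, we conclude that $\omega_{i,jl}=0$.

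\emph{Multidegree $2\epsilon_i+\epsilon_j$.}

We identify $H^2(\fp_i)\otimes\fz$ with $\Hom(\fz_0,\fz)$. For $a\in\fp_j$ and $z\in\fz_0$, the equation reads
\begin{equation}\label{mixed}
g_iD_{ji}(a)z+e_j(u_{ji}z,a)=\beta(a)g_iz.
\end{equation}
The second term lies in $S_j$. Fixing $j$ and $a$ and applying (G3), we get $D_{ji}(a)=0$ for all $i\neq j$.

Now consider the linear map $\fz\to\Hom(\fp_j,\fz)$ given by $z\mapsto\beta(\cdot)z$. By \eqref{mixed}, it sends $g_i\fz_0$ into the image of $\kappa_j$ for every $i\neq j$. By (G2), it equals $\kappa_j\circ u_j$ for some linear map $u_j:\fz\to W_j$. Then \eqref{mixed} says that $u_{ji}=u_jg_i$ for all $i\neq j$.

We replace $\psi$ by $\psi-u\circ e$, where $u=\sum_ju_j$. The new class has only components of the form $\psi_i$, and it satisfies \eqref{flat} for a new $\beta$. Equation \eqref{mixed} and (G2) show that this $\beta$ is zero.

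\emph{Multidegree $3\epsilon_i$.}

What remains of \eqref{flat} is $\psi_i\cdot e_i=0$. As $g_i$ is injective, Proposition \ref{block}(b) gives $\psi_i=0$. Hence $\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{component}]
For $n=26$, take $m=3$ and $r=8$. For $n\geq50$, write $n=6m+r$ with $8\leq r\leq13$. Then $m\geq7$, so \eqref{range} holds. Identify $\fg$ with $k^n$, and let $C$ be the closure of the image of
\[
\Phi:GL_n\times Z^2(\fq,\fz)\to\Lie_n,\qquad (g,s)\mapsto g\cdot\fg^s.
\]
The variety $C$ is irreducible. Each $\fg^s$ is a central extension of the class $2$ algebra $\fq$, and having class at most $3$ is a closed condition. So every point of $C$ is nilpotent of class at most $3$.

The image of $d\Phi$ at $(1,0)$ is $B^2(\fg,\fg)+Z^2(\fq,\fz)$. By Proposition \ref{tangent}, this is the whole tangent space $Z^2(\fg,\fg)$. The source of $\Phi$ is smooth and irreducible, so the rank of $d\Phi$ at any point is at most $\dim C$. Therefore
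\[
\dim Z^2(\fg,\fg)\leq\dim C\leq\dim_{\fg}\Lie_n\leq\dim Z^2(\fg,\fg).
\]
Thus $\Lie_n$ is smooth at $\fg$, and $C$ is the unique irreducible component through $\fg$.

A general point $\mu\in C$ lies on no other component, and its orbit has the largest dimension among the orbits in $C$. Suppose that $\mu$ lies in the closure of an orbit $O$. This closure is irreducible and contains $\mu$, so it is contained in $C$. If $\mu$ were on the boundary of $O$, then $O$ would have larger dimension than the orbit of $\mu$. Hence $\mu\in O$.
\end{proof}

\section{Complements and open questions}

The conditions in Proposition \ref{general} are open, so the maps $g_i$ can be chosen with integer entries. The smooth points that we constructed are then defined over $\mathbb Q$.

A general member of the component attached to $(m,r)$ has an abelianization of dimension $4m$. Different values of $m$ therefore give different components. As \eqref{range} allows every $m$ with $n/8\leq m\leq(n-8)/6$, the variety $\Lie_n$ has at least $n/24-O(1)$ components consisting of nilpotent algebras. By Theorem \ref{vergne}, every such component contains infinitely many orbits.

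We have not determined the smallest dimension in which the Grunewald--O'Halloran conjecture fails. By \cite{HT} and Theorem \ref{component}, it lies between $8$ and $26$.

One can also ask for rigidity within the subvariety of nilpotent brackets. If every ideal of codimension one in $\fg$ is characteristically nilpotent, then the line in Theorem \ref{vergne} stays in this subvariety, so $\fg$ is not rigid there either. We do not settle this question for other $\fg$.

Finally, the proof of Theorem \ref{vergne} uses characteristic zero to pass between $\Aut(\fh)$ and $\Der(\fh)$. We do not know whether a nilpotent Lie algebra of dimension at least $2$ can be rigid in positive characteristic.

\end{document}
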